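\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\GS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\pf}{\noindent\textbf{Proof}. }
\newcommand{\enp}{\hfill$\blacksquare$\par\medskip}

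\begin{document}
\title{The orbit method for Lie groupoids\\ and solvable Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}
We compare the $C^*$-algebra $C^*(G)$ of a Lie groupoid $G$ with its Poisson manifold $A^*(G)$. If $G$ is amenable and exponential, the ideals of $C^*(G)$ correspond bijectively to the closed unions of leaves of $A^*(G)$, and Rieffel induction corresponds to symplectic reduction. For solvable isotropy the map from primitive ideals to leaves is still continuous. In particular, the orbit map of Auslander--Kostant and Pukanszky is continuous for every simply connected solvable Lie group. These results rest on a description of the ideal lattice of the $C^*$-algebra of an arbitrary amenable groupoid.

\section{Introduction}
Landsman has shown that the passage from a Lie groupoid $G$ to its $C^*$-algebra $C^*(G)$, and the passage from $G$ to the Poisson manifold $A^*(G)$ dual to its Lie algebroid, are both functors \cite{Lan}. The parallel expresses the idea that the first object quantizes the second. In the dictionary behind it \cite{Lan2}, symplectic leaves stand for irreducible representations, and symplectic reduction stands for Rieffel induction. Closures of leaves should then match ideals \cite{Rie}. The general comparisons between $C^*(G)$ and $A^*(G)$ in \cite{LR,Fei} concern the limit $\hbar\to0$. We ask when the dictionary is exactly true. Two classical problems are involved.

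Firstly, let $G$ be a simply connected solvable Lie group. The leaves are the coadjoint orbits, and the dictionary is the orbit method \cite{Kir}. For nilpotent groups, Kirillov's conjecture that it gives a homeomorphism was proved by Brown \cite{Bro}. For exponential groups, Pukanszky \cite{Puk1} showed that convergence of orbits implies convergence of representations. The converse is much harder, and is the subject of the monograph of Leptin and Ludwig \cite{LL}. For general solvable groups, Auslander--Kostant \cite{AK} and Pukanszky \cite{Puk2} attach an orbit closure to each primitive ideal. To our knowledge, the continuity of this map has remained open.

Secondly, let $G$ be an amenable groupoid, for instance an amenable transformation group. The solution of the Effros--Hahn conjecture \cite{Sau,GR,Ren91,IW2} says that every primitive ideal of $C^*(G)$ is induced from an isotropy group. It does not give the topology of $\Prim C^*(G)$, which is what one needs to know the ideals. This topology has been found for actions of abelian groups \cite{Wil}, for compact groups and proper actions \cite{Bag,EE}, and for certain groupoids with abelian isotropy \cite{vWW}. The closest earlier work is that of Christensen and Neshveyev \cite{CN}, who use limits of isotropy groups to treat \'etale groupoids whose isotropy has local polynomial growth.

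We obtain the following results.
\begin{itemize}
\item For every amenable groupoid, with no further condition on orbits or isotropy, we describe the ideal lattice of $C^*(G)$ in terms of representations of subgroups (Theorem \ref{T1}).
\item For an amenable exponential Lie groupoid, $\Prim C^*(G)$ is homeomorphic to the space of leaf closures of $A^*(G)$ (Theorem \ref{T2}). The correspondence intertwines the two functors of \cite{Lan} (Theorem \ref{T3}).
\item For every simply connected solvable Lie group, and more generally for every amenable solvable Lie groupoid, the map from primitive ideals to leaf closures is continuous (Theorem \ref{T4}).
\end{itemize}
In the last case one cannot have a homeomorphism in general. Convergence of orbits fails to imply convergence of representations already for the oscillator group.

There are two main ideas. The subgroups of $G$ become a \emph{normal} subgroup bundle once $G$ is made to act on the space of all of them. This allows one to localize weak containment at a single point of the base, and it yields a short proof of the Leptin--Ludwig theorem on the way. Next, complex polarizations become real ones after one adjoins harmonic oscillators that rotate in the opposite sense.

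Spaces of subgroups and their representations are due to Fell \cite{Fell}, and for groupoids to Renault \cite{Ren91}; Joy \cite{Joy} used them to reprove Brown's theorem. Our use of amenability follows Sauvageot \cite{Sau}. Limits of monomial representations of nilpotent groups are central in \cite{HN,AMY}. An orbit method for groupoids was proposed by Bos \cite{Bos}.

Section 2 concerns locally compact groupoids, section 3 exponential Lie groupoids, and section 4 the solvable case.

\textbf{Notation}
Groupoids are second countable, locally compact and Hausdorff, and have a Haar system. We write $G_0$ for the base, $s$ and $t$ for source and target, $G(x)$ for the isotropy group at $x$, and $C^*(G)$ for the full $C^*$-algebra. Hilbert spaces are separable. We write $\prec$ for weak containment and $\sim$ for weak equivalence. The support of a representation consists of the irreducible representations it weakly contains. We freely use induction in stages, the fact that induction and restriction preserve $\prec$, and the fact that a direct integral is weakly contained in the family of its integrands. If $H'$ is a closed subgroup of an amenable group $H$, then every representation $\sigma$ of $H$ satisfies \cite{Gre}
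\begin{equation}
\sigma\prec\Ind_{H'}^H(\sigma|_{H'}).\label{Gr}
\end{equation}

\section{Ideals of $C^*(G)$}
\subsection{The space $\hat\GS$ of subgroups and representations}
Let $\Sigma$ be the space of closed subgroups of the isotropy groups of $G$, with the Fell topology. It is locally compact, the base point map $p:\Sigma\to G_0$ is continuous and proper, and $G$ acts on $\Sigma$ by conjugation. The group bundle
$$\CH=\{(H,h)\mid H\in\Sigma,\ h\in H\}$$
over $\Sigma$ has a Haar system \cite{Ren91}. Put $\GS=C^*(\CH)$. Its spectrum $\hat\GS$ consists of all $(H,\sigma)$ with $H\in\Sigma$ and $\sigma\in\hat H$, and $G$ acts continuously on it. A limit of characters is a character. For characters, $(H_n,\chi_n)\to(H,\chi)$ means that $H_n\to H$, and that $\chi_n(h_n)\to\chi(h)$ whenever $h_n\in H_n$ and $h_n\to h$.

Let $\tilde G=G\ltimes\Sigma$, which contains $\CH$ as a closed normal subgroup bundle. Since $p$ is proper, pullback of functions gives a homomorphism $j:C^*(G)\to C^*(\tilde G)$. Inducing $(H,\sigma)$ from $\CH$ to $\tilde G$ and composing with $j$ gives $\Ind_H^G\sigma$. Thus all these inductions come from a single Hilbert bimodule, and $(H_n,\sigma_n)\to(H,\sigma)$ implies
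\begin{equation}
\Ind_H^G\sigma\prec\{\Ind_{H_n}^G\sigma_n\}.\label{cont}
\end{equation}

We also need restriction. By the disintegration theorem \cite{Ren87}, a representation $L$ of $C^*(\tilde G)$ is the integrated form of a unitary action of $\tilde G$ on a Borel Hilbert bundle $E$ over $(\Sigma,\mu)$, with $\mu$ quasi-invariant. Almost every $H$ acts on $E_H$, so that $\Res L=\int^\oplus E_H\,d\mu(H)$ is a representation of $\GS$. For $b\in C_c(\CH)$ and $f\in C_c(\tilde G)$ put
$$b\cdot f(\gamma)=\int_H b(H,h)f(h^{-1}\gamma)\,dh,\qquad H=t(\gamma).$$
Then
\begin{equation}
L(b\cdot f)=\Res L(b)\,L(f).\label{res}
\end{equation}
This is the usual computation for restriction to isotropy \cite{Ren91,IW2}. It uses that the modular function of $\mu$ restricts to that of almost every isotropy group, and hence to that of its closed normal subgroups. By (\ref{res}), the product $b\cdot f$ extends continuously to $\GS\times C^*(\tilde G)$.

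\begin{definition}
A set $Z\subset\hat\GS$ is saturated if the following holds for all $(H,\sigma)\in\hat\GS$, with $x=p(H)$: one has $(H,\sigma)\in Z$ iff $(G(x),\rho)\in Z$ for every $\rho$ in the support of $\Ind_H^{G(x)}\sigma$.
\end{definition}

\subsection{The map $I\mapsto Z(I)$ as a bijection}
The first lemma is a form of the argument of Sauvageot \cite{Sau}.

\begin{lemma}\label{Lsau}
Let an amenable group $K$ act on a standard Borel space $Y$ with quasi-invariant measure $\mu$, and let $E$ be an equivariant Borel Hilbert bundle over $Y$. Let $y\mapsto H_y$ be an equivariant Borel map into the closed subgroups of $K$, such that $H_y$ fixes $y$. Then, as representations of $K$,
$$L^2(Y,E)\prec\int^\oplus\Ind_{H_y}^KE_y\,d\mu(y).$$
\end{lemma}

\pf We regard $L^2$-sections as half-densities. Let $W$ be the space of all $(kH_y,y)$, with the image of the class of Haar measure times $\mu$. The group $K$ acts on the first entry, and $q(kH_y,y)=ky$ is equivariant. The direct integral is $L^2(W,q^*E)$.

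The fiber of $q$ over $y$ consists of the points $(H_yk,k^{-1}y)$, so it is $H_y\backslash K$. By quasi-invariance, the measure class on $W$ disintegrates along $q$ into $\mu$ and the invariant classes on these fibers. Hence
$$L^2(W,q^*E)=\int^\oplus E_y\otimes L^2(H_y\backslash K)\,d\mu(y).$$
For a probability density $a$ on $K$, let $a_y$ be the square root of its push-forward to $H_y\backslash K$. Then $V_a\psi(y)=\psi(y)\otimes a_y$ defines an isometry from $L^2(Y,E)$ into $L^2(W,q^*E)$. Writing $ka$ for the left translate, we have $kV_a=V_{ka}k$ and
$$\|V_{ka}-V_a\|^2\leq\|ka-a\|_1.$$
By amenability, the right-hand side can be made small uniformly on any compact subset of $K$.\enp

The next lemma is the basis of all that follows. The orbit of $x$ need not be locally closed.

\begin{lemma}\label{Lkey}
Let $Z\subset\hat\GS$ be closed and invariant, let $K=G(x)$ be amenable, and let $\rho$ be a representation of $K$. If
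$\Ind_K^G\rho\prec\{\Ind_H^G\sigma\mid(H,\sigma)\in Z\}$, then
$$\rho\prec\{\Ind_H^K\sigma\mid(H,\sigma)\in Z,\ H\subset K\}.$$
\end{lemma}

\pf Let $J\subset\GS$ be the ideal with hull $Z$, and let $\tilde J\subset C^*(\tilde G)$ be the ideal generated by $J\cdot C^*(\tilde G)$. By (\ref{res}), a representation $L$ annihilates $\tilde J$ iff $\Res L$ is supported in $Z$.

For $(H,\sigma)\in Z$, the representation of $\tilde G$ induced from $(H,\sigma)$ restricts to a direct integral of conjugates of $(H,\sigma)$. It therefore annihilates $\tilde J$. Thus $j^{-1}(\tilde J)\subset\ker\Ind_H^G\sigma$, and the hypothesis gives $j^{-1}(\tilde J)\subset\ker\Ind_K^G\rho$. So $\Ind_K^G\rho$ is a representation of a $C^*$-subalgebra of $C^*(\tilde G)/\tilde J$. A representation of a subalgebra is contained in the restriction of a representation of the whole algebra \cite[2.10.2]{Dix1}. Hence $\Ind_K^G\rho$ is a subrepresentation of $L\circ j$, for some $L$ with $\Res L$ supported in $Z$.

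The orbit $O$ of $x$ is $\sigma$-compact. The spectral projection of the invariant Borel set $p^{-1}(O)$ commutes with $L$. Its range contains the space of $\Ind_K^G\rho$, on which $C_0(G_0)$ has spectral measure concentrated on $O$. So we may assume that $L$ is concentrated on $p^{-1}(O)$.

We now apply imprimitivity. Give $G|_O$ the topology of $(s^{-1}(x)\times s^{-1}(x))/K$, and $p^{-1}(O)$ that of $s^{-1}(x)\times_K\Sigma_x$, where $\Sigma_x=p^{-1}(x)$. This changes neither the Borel structures nor the Haar systems. By disintegration, representations concentrated over $O$ and their intertwiners are therefore those of the retopologized groupoids. These are equivalent, in the sense of \cite{MRW}, to $K$ and $K\ltimes\Sigma_x$, respectively.

It follows that $L$ is induced from a $K$-equivariant Hilbert bundle $E$ over $(\Sigma_x,\mu)$, for some quasi-invariant $\mu$. Then $L\circ j=\Ind_K^GL^2(\Sigma_x,E)$, and $\rho$ is a subrepresentation of $L^2(\Sigma_x,E)$. Moreover, $\Res L$ is a direct integral over $O\times\Sigma_x$ of conjugates of the $E_H$. Since $Z$ is invariant and $J$ is separable, $E_H$ is supported in $Z$ for almost every $H$. Lemma \ref{Lsau}, applied to the tautological family of subgroups over $\Sigma_x$, finishes the proof.\enp

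We recall the theorems of Ionescu and Williams \cite{IW1,IW2}. If $\rho\in\widehat{G(x)}$, then $\Ind_{G(x)}^G\rho$ is irreducible. If $G$ is amenable, every primitive ideal of $C^*(G)$ is the kernel of such a representation.

\begin{theorem}\label{T1}
Let $G$ be an amenable groupoid. The map
$$I\mapsto Z(I)=\{(H,\sigma)\in\hat\GS\mid I\subset\ker\Ind_H^G\sigma\}$$
is an order-reversing bijection from the ideals of $C^*(G)$ onto the closed invariant saturated subsets of $\hat\GS$.
\end{theorem}

\pf The set $Z(I)$ is invariant. It is closed by (\ref{cont}), and saturated by induction in stages. Since every ideal is an intersection of primitive ones, the result just recalled shows that $Z(I)$ determines $I$.

Given a closed invariant saturated set $Z$, let $I$ be the intersection of the $\ker\Ind_H^G\sigma$ over $Z$. Then $Z\subset Z(I)$. Let $(K,\rho)\in Z(I)$, where $K=G(x)$; this group is amenable because $G$ is. By Lemma \ref{Lkey} and saturation, $\rho\prec\{\rho'\mid(K,\rho')\in Z\}$. As $Z$ is closed, $(K,\rho)\in Z$. So $Z$ and $Z(I)$ agree on full isotropy groups. Both being saturated, they are equal.\enp

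\section{The orbit method for exponential groupoids}
\subsection{Leaves of $A^*(G)$ and monomial representations}
Let $G$ be a Lie groupoid with Lie algebroid $A(G)$, and let $\fg(x)\subset A_x(G)$ be the Lie algebra of $G(x)$. By a \emph{leaf} of $A^*(G)$ we mean an orbit of the cotangent groupoid $T^*(G)$. If $G$ is s-connected, these are the symplectic leaves \cite{CDW}.

The source and target of a covector at an arrow $g:x\to x'$ are its restrictions to $\ker dt$ and $\ker ds$, translated to the units. These two subspaces intersect in $g\cdot\fg(x)$. Hence $\xi\in A_x^*(G)$ and $\xi'\in A^*_{x'}(G)$ lie on the same leaf iff some arrow conjugates $\xi|_{\fg(x)}$ to $\xi'|_{\fg(x')}$.

A union of leaves is called \emph{invariant}; its closure is again invariant. For a closed invariant set $C$, the fiber $C\cap A_x^*(G)$ is the preimage of a closed $G(x)$-invariant set $C_x\subset\fg(x)^*$. Let $\CL(G)$ be the quotient of $A^*(G)$ in which two points are identified when their leaves have the same closure. Its closed subsets correspond to the closed invariant sets.

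\begin{definition}
A Lie groupoid is solvable if each $G(x)$ is amenable and its identity component $G(x)^0$ is solvable and simply connected. It is exponential if
$\exp:\bigcup_x\fg(x)\to\bigcup_xG(x)$
is a homeomorphism for the topologies inherited from $A(G)$ and $G$.
\end{definition}

Exponential groupoids are solvable \cite{FL}. Examples are exponential groups, their actions with connected stabilizers, foliations without holonomy, and tangent groupoids of filtered manifolds. Every action of a simply connected solvable group defines an amenable solvable groupoid. Recall that connected Lie subgroups of such a group are closed and simply connected.

\begin{definition}
Let $G$ be solvable. A pair $(\fh,\xi)$ consists of a subalgebra $\fh\subset\fg(x)$ and an element $\xi\in A_x^*(G)$ with $\xi([\fh,\fh])=0$. Let $H$ be the connected subgroup with Lie algebra $\fh$, let $\chi_\xi$ be its character with differential $i\xi$, and put $\Ind(\fh,\xi)=\Ind_H^G\chi_\xi$.

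The pair lies in an invariant set $C$ if $\xi+\fh^\perp\subset C$, where $\fh^\perp\subset A_x^*(G)$ is the annihilator. The family of all $\Ind(\fh,\xi)$ with $(\fh,\xi)$ lying in $C$ is called $\CM(C)$.
\end{definition}

\begin{lemma}\label{Lloc}
Let $G$ be solvable, let $C\subset A^*(G)$ be closed and invariant, and let $\rho$ be a representation of $G(x)$. If $\Ind_{G(x)}^G\rho\prec\CM(C)$, then $\rho|_{G(x)^0}\prec\CM(C_x)$.
\end{lemma}

\pf Let $Z$ be the closure of the invariant set of all $(H,\chi_\xi)$ coming from pairs that lie in $C$. Let $(P,\chi)=\lim(H_n,\chi_{\xi_n})$ be a point of $Z$ with $P\subset G(x)$. By Lemma \ref{Lkey}, it suffices to prove that $(\Ind_P^{G(x)}\chi)|_{G(x)^0}\prec\CM(C_x)$.

Along a subsequence, $\fh_n$ converges to a subalgebra $\fh\subset\fg(x)$. If $X_n\in\fh_n$ and $X_n\to X$, then $\exp rX_n\to\exp rX$ for all $r\in\R$. Hence $\exp rX\in P$, and
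$$e^{ir\xi_n(X_n)}\to\chi(\exp rX)\qquad(r\in\R).$$
Choose $\xi\in A_x^*(G)$ with $d\chi=i\xi$ on $\fh$. It follows that $\xi_n(X_n)\to\xi(X)$. So each point of $\xi+\fh^\perp$ is a limit of points of $\xi_n+\fh_n^\perp$, and $(\fh,\xi)$ lies in $C$.

By (\ref{Gr}), $\Ind_P^{G(x)}\chi\prec\Ind_H^{G(x)}\chi_\xi$. The restriction of the latter to $G(x)^0$ is a direct sum of conjugates of $\Ind_H^{G(x)^0}\chi_\xi$, all of which belong to $\CM(C_x)$.\enp

From now on $S$ denotes a simply connected solvable Lie group with Lie algebra $\fs$. If $C\subset\fs^*$ annihilates an ideal, then this ideal is contained in $\fh$ for every pair $(\fh,\ell)$ lying in $C$. Thus $\CM(C)$ may equally well be formed in the quotient group. If $\fa$ is an abelian ideal and $y=\ell|_\fa$ has stabilizer $S_y$, then
\begin{equation}
(\exp\fa)\ell=\ell+\fs_y^\perp.\label{aff}
\end{equation}

\begin{lemma}\label{Lfou}
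Let $(\fh,\ell)$ lie in an invariant set $C\subset\fs^*$, and let $\fa$ be an abelian subalgebra normalized by $\fh$. Then $\Ind(\fh,\ell)$ is weakly contained in the family of those $\Ind(\fh',\ell')$ for which $(\fh',\ell')$ lies in $C$ and $\fa\subset\fh'$.
\end{lemma}

\pf Let $K=H\exp\fa$ and $Y=\{y\in\fa^*\mid y=\ell\text{ on }\fa\cap\fh\}$. Fourier transformation along $\fa$ realizes $\Ind_H^K\chi_\ell$ on $L^2(Y)$. Here $\exp\fa$ acts by multiplication with $e^{iy}$, and $H$ acts by $\chi_\ell$ times its natural action on half-densities. Apply Lemma \ref{Lsau} to the identity components of the stabilizers in $K$. This gives
$$\Ind(\fh,\ell)\prec\{\Ind(\fh_y+\fa,\ell')\mid\ell'\in\ell+\fh^\perp,\ y=\ell'|_\fa\},$$
where $\fh_y$ is the stabilizer of $y$ in $\fh$.

To see that these pairs lie in $C$, take $\ell''\in\ell'+(\fh_y+\fa)^\perp$. For $X\in\fa$, the restriction of $(\exp(-X))\ell''$ to $\fh$ is $\ell''+y([X,\cdot\,])$. The functionals $y([X,\cdot\,])$ fill out the annihilator of $\fh_y$ in $\fh^*$, and $\ell''-\ell$ vanishes on $\fh_y$. So a conjugate of $\ell''$ belongs to $\ell+\fh^\perp\subset C$.\enp

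\begin{lemma}\label{Lred}
Let $\fa$ be an abelian ideal of $\fs$, let $y\in\fa^*$, and let $\rho$ be a representation of $S_y$ that equals the scalar $e^{iy}$ on $\exp\fa$. For a closed invariant set $C\subset\fs^*$, the set
$$C_y=\{\ell|_{\fs_y}\mid\ell\in C,\ \ell|_\fa=y\}$$
is closed and invariant, and its preimage in $\fs^*$ is contained in $C$. If $\Ind_{S_y}^S\rho\prec\CM(C)$, then $\rho|_{S_y^0}\prec\CM(C_y)$.
\end{lemma}

\pf Let $G=S\ltimes\fa^*$ be the action groupoid. By (\ref{aff}), the closed subset $\tilde C=\{(\ell|_\fa,\ell)\mid\ell\in C\}$ of $A^*(G)=\fa^*\times\fs^*$ is invariant, and $\tilde C_y=C_y$. This proves the first assertion.

The algebra $C^*(G)=C^*(\exp\fa)\rtimes S$ maps onto $C^*(S)$. Let $H\supset\exp\fa$, and let $\sigma$ be a representation of $H$ that equals a scalar $e^{iy'}$ on $\exp\fa$. Then $\Ind_H^S\sigma$ pulls back to $\Ind_H^G\sigma$, where $H$ is seen as a subgroup of $G(y')$. Lemma \ref{Lfou} therefore gives $\Ind_{G(y)}^G\rho\prec\CM(\tilde C)$, and Lemma \ref{Lloc} applies.\enp

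\subsection{The map $\xi\mapsto\ker\pi_\xi$ as a homeomorphism}
For an exponential group $S$ we use the following classical facts \cite{FL}.
\begin{itemize}
\item[(E1)] There is a bijection $S\ell\mapsto\pi_\ell$ from $\fs^*/S$ to $\hat S$, compatible with quotients of $S$. One has $\pi_\ell=\Ind(\fp,\ell)$ for a pair lying in $S\ell$.
\item[(E2)] If $\fa$ is an abelian ideal and $y=\ell|_\fa$, then $S_y$ is connected and $\pi_\ell=\Ind_{S_y}^S\pi_{\ell|\fs_y}$.
\item[(E3)] For every pair, $\Ind(\fh,\ell)\sim\{\pi_{\ell'}\mid\ell'\in\ell+\fh^\perp\}$.
\end{itemize}
The last one combines Fujiwara's decomposition of monomial representations with the continuity of $\ell\mapsto\pi_\ell$ \cite{Puk1}. We do not use \cite{LL}; in view of (E1), the next lemma reproves its main theorem.

\begin{lemma}\label{Lexp}
Let $S$ be exponential and let $C\subset\fs^*$ be closed and invariant. If $\pi_\ell\prec\CM(C)$, then $\ell\in C$.
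\end{lemma}

\pf We use induction on $\dim\fs$, the claim being clear for $\dim\fs\leq1$. In higher dimension there is an abelian ideal $\fa$ that is noncentral or has dimension at least 2. For otherwise a minimal ideal $\fz$ is a central line, and a minimal ideal of $\fs/\fz$ is a plane whose preimage is a Heisenberg algebra. Then $\fs$ acts on this plane irreducibly and with trace zero. This produces a nonzero imaginary eigenvalue, which an exponential algebra does not have.

Put $y=\ell|_\fa$. If $\fs_y=\fs$, then $[\fs,\fa]\subset\ker y$, so that $\ker y\neq0$. Hence in any case
\begin{equation}
\dim(\fs_y/\ker y)<\dim\fs.\label{drop}
\end{equation}
By (E2) and Lemma \ref{Lred}, $\pi_{\ell|\fs_y}\prec\CM(C_y)$. The induction hypothesis for $\fs_y/\ker y$ gives $\ell|_{\fs_y}\in C_y$, whence $\ell\in C$.\enp

For an exponential groupoid $G$ and $\xi\in A_x^*(G)$, put
$$\pi_\xi=\Ind_{G(x)}^G\pi_{\xi|\fg(x)}.$$
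This representation is irreducible, and up to equivalence it depends only on the leaf of $\xi$. For a closed invariant set $C$ put $I(C)=\bigcap_{\xi\in C}\ker\pi_\xi$.

\begin{theorem}\label{T2}
Let $G$ be an exponential Lie groupoid, and let $B\subset A^*(G)$ be invariant. Then $\pi_\xi\prec\{\pi_\eta\mid\eta\in B\}$ iff $\xi\in\overline B$.

If $G$ is also amenable, then $\xi\mapsto\ker\pi_\xi$ induces a homeomorphism
$$\CL(G)\cong\Prim C^*(G),$$
and $C\mapsto I(C)$ is an order-reversing bijection from the closed invariant subsets of $A^*(G)$ onto the ideals of $C^*(G)$.
\end{theorem}

\pf By (E1), $\pi_\eta\in\CM(\overline B)$ for $\eta\in B$. So the weak containment implies $\xi\in\overline B$, by Lemmas \ref{Lloc} and \ref{Lexp}.

Conversely, let $\xi_n\in B$ and $\xi_n\to\xi$. Write $\pi_{\xi_n}=\Ind(\fp_n,\xi_n)$, and pass to a subsequence with $\fp_n\to\fp$. Then $(\fp,\xi)$ is a pair. Because $\exp$ is a homeomorphism, $(\exp\fp_n,\chi_{\xi_n})\to(\exp\fp,\chi_\xi)$ in $\hat\GS$. By (E3) and (\ref{cont}),
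$$\pi_\xi\prec\Ind(\fp,\xi)\prec\{\pi_{\xi_n}\}.$$

Thus $\CL(G)\to\Prim C^*(G)$ is well defined, and is a homeomorphism onto its image. For amenable $G$ it is surjective by \cite{IW2} and (E1).\enp

\subsection{The map $C\mapsto I(C)$ as a natural transformation}
Let $G\rightarrowtail M\leftarrowtail G'$ be a regular bibundle, with base maps $\tau:M\to G_0$ and $\sigma:M\to G_0'$. This means that the $G$ action is principal over $\sigma$ and that the $G'$ action is proper. The functors of \cite{Lan} assign to $M$ a $C^*(G)$-$C^*(G')$ Hilbert bimodule $\mathcal E(M)$ and a dual pair
$$A^*(G)\stackrel{J_L}{\longleftarrow}T^*(M)\stackrel{J_R}{\longrightarrow}A^*(G'),$$
whose legs are dual to the infinitesimal actions.

\begin{theorem}\label{T3}
Let $G$ and $G'$ be exponential, and let $C\subset A^*(G')$ be closed and invariant. The ideal of $C^*(G)$ obtained from $I(C)$ by Rieffel induction along $\mathcal E(M)$ is $I\big(\overline{J_L(J_R^{-1}(C))}\big)$.
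\end{theorem}

\pf Let $m\in M$, $x=\tau(m)$ and $y=\sigma(m)$. The equation $mh=\phi(h)m$ defines a proper homomorphism $\phi:G'(y)\to G(x)$. An exponential group has no nontrivial compact subgroup, so $\phi$ is a closed embedding and both actions are free. The infinitesimal actions embed $A_x(G)$ and $A_y(G')$ in $T_m(M)$. The first image is $\ker d\sigma$, so the images intersect in that of $\fg'(y)$. Hence
\begin{equation}
J_L\big(J_R^{-1}(C)\cap T_m^*(M)\big)=\{\xi\in A_x^*(G)\mid\xi\circ d\phi\in C_y\}.\label{red}
\end{equation}

Let $\eta\in C\cap A_y^*(G')$, and write $\pi_\eta=\Ind_P^{G'}\chi_\eta$ as in (E1). Induction from $P$ is given by the $G'$-$P$ bibundle $s^{-1}(y)$. Its composition with $M$ is $\sigma^{-1}(y)\cong s^{-1}(x)$, on which $P$ acts through $\phi$. By functoriality of $C^*$ \cite{Lan}, the bimodule $\mathcal E(M)$ induces $\pi_\eta$ to $\Ind_{\phi(P)}^G(\chi_\eta\circ\phi^{-1})$. By (E3), this is weakly equivalent to the family of $\pi_\xi$ with $\xi\circ d\phi=\eta$ on $\fp$. Since $(\fp,\eta)$ lies in $C$, these $\xi$ fill out exactly the set (\ref{red}) as $\eta$ varies.\enp

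\section{The orbit method for solvable groups and groupoids}
\subsection{The oscillator extensions $S^U$}
Let $\beta_1,\dots,\beta_r\in\fs^*$ vanish on $[\fs,\fs]$. The \emph{rotation module} with these weights is the symplectic space $(U,\omega)$ with symplectic basis $p_j,q_j$, on which $X\in\fs$ acts by $p_j\mapsto-\beta_j(X)q_j$ and $q_j\mapsto\beta_j(X)p_j$. Let
$$\fs^U=\fs\ltimes(U\oplus\R z),\qquad[u,u']=\omega(u,u')z,$$
and let $S^U$ be the corresponding simply connected group. We write functionals on $\fs^U$ as triples in $\fs^*\times U^*\times\R$. For an invariant set $C\subset\fs^*$, the invariant set generated by the points $(\ell,0,1)$ with $\ell\in C$ is
$$C^U=\{(\ell+\Phi(v),v,1)\mid\ell\in C,\ v\in U^*\},$$
where
$$\Phi(v)=\tfrac12\sum_j\big(v(p_j)^2+v(q_j)^2\big)\beta_j.$$
It is closed if $C$ is.

Let $W_U$ be the Fock representation of $S^U$, in which $z$ acts as $i$ and $S$ fixes the vacuum. Its restriction to $S$ is a direct sum of characters $\chi_\nu$, where $\nu=\sum k_j\beta_j$ with integers $k_j\geq0$. \emph{Each such $\nu$ is a value of $\Phi$.}

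By the Stone--von Neumann theorem, $\pi\mapsto\pi^U=\pi\otimes W_U$ is an equivalence between the representations of $S$ and those of $S^U$ in which $z$ acts as $i$. It preserves $\prec$ in both directions, and it commutes with induction.

Let $L\subset U$ be an isotropic subspace that is invariant under a connected subgroup $K\subset S$, and let $L^\omega$ be its symplectic orthogonal. Then $U=\C^r$ is the orthogonal sum of $\C L$ and a rotation module $U'\cong L^\omega/L$ of $\fk$. As representations of $K^U$,
\begin{equation}
\Ind\big(\fk\oplus L\oplus\R z,\,(0,0,1)\big)\cong\overline{W_{U'}|_K}\otimes W_U.\label{fock}
\end{equation}
It suffices to check this on the two summands. On $\C L$ the left-hand side is the Schr\"odinger model, in which $K$ acts orthogonally and fixes the Gaussian. On $U'$ the formula is the Weyl transform $L^2(U')\cong\overline{W_{U'}}\otimes W_{U'}$.

\begin{lemma}\label{Lbase}
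Let $M$ be a simply connected Lie group for which $\fc=[\fm,\fm]$ is central. Let $V$ be a rotation module of $\fm$, and let $D\subset\fm^*$ be closed and invariant. If $\pi_\mu^V\prec\CM(D^V)$, then $\mu\in D$.
\end{lemma}

\pf We show that $\Ind(\fh,\ell)\prec\CM(D)\otimes W_V$ for every pair lying in $D^V$. This gives $\pi_\mu\prec\CM(D)$, and Lemma \ref{Lexp} applies.

By Lemma \ref{Lfou} we may assume that $\fc\oplus\R z\subset\fh$. Let $\fk$ be the projection of $\fh$ to $\fm$. Then $L=\fh\cap V$ is isotropic and $\fk$-invariant, and
\begin{equation}
[\fh,\fh]\subset\fc\oplus L\oplus\R z.\label{comm}
\end{equation}
If $V'=L^\omega/L$ has a nonzero $\fk$-fixed vector, then $L$ is contained in a larger invariant isotropic subspace $L_1$. In that case we apply Lemma \ref{Lfou} with $\fa=\fc\oplus L_1\oplus\R z$, which increases $\dim(\fh\cap V)$. After finitely many steps we are left with pairs for which $V'$ has no nonzero fixed vector.

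The group $H$ acts on the affine space of functionals on $V\oplus\R z$ that agree with $\ell$ on $L\oplus\R z$. The quotient of this space by the translations $\exp L$ is an affine space over $V'$. By (\ref{comm}), $H$ acts on it through a commutative group. Some element of $H$ has no eigenvalue 1 on $V'$. It has a unique fixed point, which is then fixed by all of $H$. Conjugating the pair by an element of $\exp V$, we may assume that this point is represented by the functional that vanishes on $V$. This says that $\ell|_L=0$, and that the $V$-component of every element of $\fh$ lies in $L$. Thus $\fh=\fk\oplus L\oplus\R z$.

By (\ref{fock}),
$$\Ind(\fh,\ell)\cong\bigoplus_\nu\big(\Ind_K^M\chi_{\ell-\nu}\big)\otimes W_V,$$
where $\nu\in\fk^*$ runs through the weights of $W_{V'}$. Each $\nu$ equals $\Phi(v)|_\fk$ for some $v\in V^*$ vanishing on $L$. Suppose that $\mu'\in\fm^*$ restricts to $\ell-\nu$ on $\fk$. Then $(\mu'+\Phi(v),v,1)$ agrees with $\ell$ on $\fh$. It therefore belongs to $D^V$, so that $\mu'\in D$. Hence $\Ind_K^M\chi_{\ell-\nu}\in\CM(D)$.\enp

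\subsection{The orbit of an irreducible representation}
The restriction of an irreducible representation to a closed normal subgroup is weakly equivalent to the family of conjugates of a single irreducible representation. (Its kernel is prime among invariant ideals, so its support has a dense orbit by Baire's theorem.) We call such a representation a \emph{component} of the restriction.

\begin{definition}\label{Dpar}
Let $\pi\in\hat S$ and $\fn=[\fs,\fs]$. The parameters $\ell\in\fs^*$ of $\pi$ are defined by recursion on $\dim\fs$.

(i) Suppose that $\fn$ contains a nonzero abelian ideal $\fa$ of $\fs$ which is noncentral, or has dimension at least 2, or acts trivially in $\pi$. By \cite{GR}, $\pi\sim\Ind_{S_y}^S\rho$ for some $y\in\fa^*$ and some $\rho\in\hat S_y$ equal to $e^{iy}$ on $\exp\fa$. Let $\rho'$ be a component of $\rho|_{S_y^0}$. It descends to the group of $\fs_y/\ker y$, and (\ref{drop}) holds. Any $\ell$ whose restriction to $\fs_y$ is the pullback of a parameter of $\rho'$ is a parameter of $\pi$.

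(ii) Otherwise $\fn$ is zero or a Heisenberg algebra, possibly of dimension one \cite[4.6.2]{Dix2}. If $\fn=0$, then $\pi=\chi_\ell$ has parameter $\ell$. If not, the center of $\fn$ is central in $\fs$, and is spanned by an element $z_0$ acting as $i$. Choose $y\in\fn^*$ with $y(z_0)=1$, and put $V=\ker y$ and $\fm=\fs_y$. Then $\fs=\fm\oplus V$ and $[\fm,\fm]\subset\R z_0$. The symplectic $\fm$-module $V$ has no nonzero invariant isotropic subspace, so it is a rotation module. Thus $\fs=\fm^V/\R(z-z_0)$, and $\pi$ pulls back to $\pi_\mu^V$ for some $\mu\in\fm^*$. The extension of $\mu$ by zero on $V$ is a parameter of $\pi$.
\end{definition}

This is the usual Mackey analysis. Step (i) is induction in stages, and step (ii) is holomorphic induction from a positive polarization. So $\overline{S\ell}$ is the orbit closure attached to $\ker\pi$ in \cite{AK,Puk2}. We do not rely on that theory: independence of all choices will follow from Theorem \ref{T4}.

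Let $\CU(\fs)$ be the finite set of rotation modules with at most $\dim\fs$ weights, each of which is the imaginary part of a root of $\fs$.

\begin{lemma}\label{Lpar}
Let $\ell$ be a parameter of $\pi\in\hat S$.
\begin{itemize}
\item[(a)] There is $U\in\CU(\fs)$ with $\pi^U\prec\CM((S\ell)^U)$.
\item[(b)] Let $U$ be any rotation module, and let $C\subset\fs^*$ be closed and invariant. If $\pi^U\prec\CM(C^U)$, then $\ell\in C$.
\end{itemize}
\end{lemma}

\pf We follow the recursion, and begin with case (i). Put $\ell'=\ell|_{\fs_y}$.

For (a), the induction hypothesis gives $\rho'^{\,U}\prec\CM((S_y^0\ell')^U)$ for some $U\in\CU(\fs_y/\ker y)$. The ideal $\fa/\ker y$ is central in $(\fs_y/\ker y)^U$, and acts by $e^{i\ell'}$ in every member of this family. Hence $\ell|_\fa=y$. By (\ref{aff}), the preimage of $S_y^0\ell'$ in $\fs^*$ is then contained in $S\ell$. The roots of a subquotient are restrictions of roots of $\fs$, so $U$ extends to a member of $\CU(\fs)$. A pair lying in $(S_y^0\ell')^U$ thus extends to a pair lying in $(S\ell)^U$. By (\ref{Gr}),
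$$\pi\prec\Ind_{S_y^0}^S(\rho|_{S_y^0})\sim\Ind_{S_y^0}^S\rho'.$$
Tensoring with $W_U$ and inducing in stages proves (a).

For (b), note that $\fa\subset[\fs,\fs]$ acts trivially on $U$. So $\fa$ is an abelian ideal of $\fs^U$, the stabilizer of $y$ is the preimage of $S_y$, and $(C^U)_y=(C_y)^U$. The representation $\pi^U$ is weakly equivalent to the one induced from $\rho\otimes W_U$. Lemma \ref{Lred} gives $\rho'^{\,U}\prec\CM((C_y)^U)$. By the induction hypothesis $\ell'\in C_y$, whence $\ell\in C$.

We turn to case (ii). If $\fn=0$, then (a) holds with $U=0$, and (b) is Lemma \ref{Lbase}. Otherwise, for any rotation module $U$, the algebras $\fs^U$ and $\fm^{V\oplus U}$ have the same quotient by $\R(z-z_0)$. The representations $\pi^U$ and $\pi_\mu^{V\oplus U}$ descend to the same representation of it. If $C$ is an invariant subset of the hyperplane $\{z_0=1\}$, and $D=\{\mu'\in\fm^*\mid(\mu',0)\in C\}$, then $C^U$ and $D^{V\oplus U}$ descend to the same set.

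For (a), give $U$ the weights opposite to those of $V$. Since $V\cong\fn/\R z_0$, we have $U\in\CU(\fs)$. The graph $L\subset V\oplus U$ of complex conjugation is an invariant Lagrangian subspace, and $\Phi$ vanishes on its annihilator. Write $\pi_\mu=\Ind(\fp,\mu)$ as in (E1). By (\ref{fock}),
$$\pi_\mu^{V\oplus U}=\Ind\big(\fp\oplus L\oplus\R z,\,(\mu,0,1)\big),$$
and this pair lies in $(M\mu)^{V\oplus U}$.

For (b), Lemma \ref{Lred} applied to the central ideal $\R z_0$ of $\fs^U$ allows us to replace $C$ by $C\cap\{z_0=1\}$. Then $\pi_\mu^{V\oplus U}\prec\CM(D^{V\oplus U})$. Lemma \ref{Lbase} gives $\mu\in D$, that is, $\ell\in C$.\enp

\subsection{The orbit map as a continuous map}
Let $G$ be a solvable Lie groupoid and let $\rho\in\widehat{G(x)}$. By a parameter of $\Ind_{G(x)}^G\rho$ we mean any $\xi\in A_x^*(G)$ that restricts to a parameter of a component of $\rho|_{G(x)^0}$.

\begin{theorem}\label{T4}
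Let $G$ be a solvable Lie groupoid. Let $\pi$ and $\pi_i$ be induced from irreducible representations of isotropy groups, with parameters $\xi$ and $\xi_i$. If $\pi\prec\{\pi_i\}$, then $\xi$ belongs to the closure $C$ of the union of the leaves through the $\xi_i$.

Hence for amenable $G$ there is a well-defined continuous map
$$\Prim C^*(G)\to\CL(G),\qquad\ker\pi\mapsto[\xi].$$
In particular, this holds for every simply connected solvable Lie group.
\end{theorem}

\pf First let $G=S$ be a simply connected solvable group. For a closed invariant set $B\subset\fs^*$, put
$$F(B)=\bigcup_{U\in\CU(\fs)}\{\pi\in\hat S\mid\pi^U\prec\CM(B^U)\}.$$
This is a finite union of closed sets. By Lemma \ref{Lpar}, a representation belongs to $F(B)$ as soon as one of its parameters lies in $B$, and then all of them do. So the $\pi_i$ belong to $F(C)$, hence so does $\pi$, and $\xi\in C$. This proves the theorem for such groups.

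In general, write $\pi=\Ind_{G(x)}^G\rho$. Let $Z$ be the closure of the invariant set
$$\{(G(x')^0,\sigma)\mid x'\in G_0,\ \sigma\in F(C_{x'})\}.$$
By (\ref{Gr}), each $\pi_i$ is weakly contained in a representation induced from a point of $Z$. By Lemma \ref{Lkey}, it suffices to prove the following claim: if $(H,\sigma)\in Z$ and $H\subset G(x)$, then $(\Ind_H^{G(x)}\sigma)|_{G(x)^0}$ is supported in $F(C_x)$.

Let $(H,\sigma)=\lim(S_n,\sigma_n)$, where $S_n=G(x_n)^0$ and $\sigma_n^{U_n}\prec\CM(C_{x_n}^{U_n})$ with $U_n\in\CU(\fs_n)$. Choose a complete invariant flag in the complexification of each $\fs_n$. Along a subsequence, the $\fs_n$ converge to a subalgebra $\fs\subset\fg(x)$, the flags converge, and the weights of $U_n$ belong to the same steps of the flag for all $n$. We may then write $U$ for $U_n$.

Every element of $H$ is a limit of elements of the $S_n$. So the connected subgroup $S$ with Lie algebra $\fs$ is normal in $H$, and $H$ preserves the limit flag. Letting $H$ rotate $U$ by the phases of its characters on this flag, we obtain a continuous action on $U$ of the group bundle over $\mathbb N\cup\{\infty\}$ with fibers $S_n$ and $H$. Its semidirect product with the Heisenberg group is a group bundle with Haar system, whose fibers are the $S_n^U$ and an amenable group $H^U$. In the spectrum of its $C^*$-algebra, $\sigma_n^U\to\sigma\otimes W_U$.

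Let $D\subset\fs^*$ be the set of limit points of sequences $\mu_n\in C_{x_n}$. It is closed and $H$-invariant. Since $C$ is closed, the preimage of $D$ in $\fg(x)^*$ is contained in $C_x$. Apply Lemma \ref{Lkey} to the last bundle at the point $\infty$, using the closure of the characters defined by the pairs that lie in the $C_{x_n}^U$. Exactly as in the proof of Lemma \ref{Lloc}, the limit pairs lie in $D^U$. Restricting to the normal subgroup $S^U$ of $H^U$, we find
$$(\sigma|_S)^U\prec\CM(D^U).$$

The weights of $U$ are imaginary parts of roots of $\fs$, so $U$ extends to a rotation module of $\fg(x)$. Induction in stages gives
$$\big(\Ind_S^{G(x)^0}\sigma|_S\big)^U\prec\CM(C_x^U).$$
By Lemma \ref{Lpar}, $\Ind_S^{G(x)^0}\sigma|_S$ is supported in $F(C_x)$. So are its conjugates under $G(x)$, since $C_x$ is $G(x)$-invariant. Finally, $\Ind_H^{G(x)}\sigma\prec\Ind_S^{G(x)}\sigma|_S$ by (\ref{Gr}), and the restriction of the latter to $G(x)^0$ is a direct sum of these conjugates. This proves the claim.

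For amenable $G$, every primitive ideal is the kernel of a representation of the kind considered \cite{IW2}. The first assertion, applied to two representations with the same kernel, shows that the orbit map is well defined. Applied to arbitrary families, it shows that this map is continuous.\enp

The converse implication fails. Let $\fs=\R^U$ be the oscillator algebra, with one weight equal to 1, and let $\pi_\lambda$ have parameter $(0,0,\lambda)$, where $\lambda>0$. As $\lambda\to0$, the orbits $\{(|v|^2/2\lambda,v,\lambda)\}$ accumulate at every point $(h,0,0)$ with $h\geq0$. But in each $\pi_\lambda$ the generator of $\R$ has spectrum $\{0,1,2,\dots\}$. So the character with parameter $(h,0,0)$ can be a limit only if $h$ is an integer.

Thus for amenable solvable $G$ the leaves of $A^*(G)$ always make $C^*(G)$ a $C^*$-algebra over the space $\CL(G)$, and for amenable exponential $G$ they determine all its ideals.

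\end{document}
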